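\documentclass[11pt]{amsart}
\usepackage[a4paper,text={155mm,230mm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\ts{\widetilde{s}}
\def\uR{\underline{R}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\hol}{hol}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[The Whitehead doubling filtration]{The Whitehead doubling filtration of the smooth knot concordance group}
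\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every graded quotient of the filtration of the smooth knot concordance group by iterated Whitehead doubles has infinite rank. This settles the Whitehead case of a question of Hedden and Pinz\'on-Caicedo, and gives the topologically slice example sought by Cha and Kim. From the second level on, the same holds for every unknotted winding number zero pattern whose iterates are detected by the instanton invariant $\ts$. We also prove that $\ts$ vanishes on the intersection of the filtration, and that a knot with $\ts\ne0$ bounds no Casson handle of bounded branching in the 4-ball. The main tool is an energy gap for instantons that comes from perfect subgroups of the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

In dimension 3, a knot remembers the satellite constructions from which it was built, because they leave incompressible tori in its exterior. It is a basic problem to decide how much of this survives in dimension 4, where knots are considered up to concordance. In this paper $\cC$ denotes the \emph{smooth} knot concordance group.

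Since the work of Cochran, Orr and Teichner~\cite{COT}, the standard measure of the depth of a companion has been the derived series of the fundamental group. This measure says nothing about the best known satellite construction, the untwisted positive Whitehead doubling $\Wh$. The group of $\Wh(K)$ has perfect commutator subgroup, and $\Wh(K)$ is topologically slice~\cite{FQ}. On the other hand, iterated Whitehead doubles are the building blocks of Casson handles, and so they are central to the comparison of the smooth and topological categories. We show that their depth is measured by the energy of instantons. The source of the energy is the perfectness that makes the derived series useless.

\subsubsection*{The question}

A pattern $P\subset S^1\times D^2$ defines an operator $P\colon\cC\to\cC$. The images of its iterates generate subgroups
\[
\cC\supset\langle P(\cC)\rangle\supset\langle P^2(\cC)\rangle\supset\cdots,
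\]
which form the \emph{$P$-filtration} of Hedden and Pinz\'on-Caicedo.

\begin{question}[{\cite[Question~5]{HPC}}]\label{question:main}
Let $P$ be a non-constant operator with winding number zero. Is the rank of $\langle P^n(\cC)\rangle/\langle P^{n+1}(\cC)\rangle$ infinite for every $n\ge0$?
\end{question}

Let $U$ be the unknot. Cha and Kim~\cite{CK} used $L^2$-signatures to answer Question~\ref{question:main} affirmatively when the axis of $P$ has nonzero Blanchfield self-pairing in the Alexander module of $P(U)$. In \cite[Remark~1.1]{CK} they single out the case in which all the knots $P(K)$ are topologically slice, with $\Wh$ as the model. They point out the difficulty of finding even one such $P$ with an affirmative answer.

The individual terms of the filtration are better understood. Hedden and Kirk~\cite{HK} proved that $\langle\Wh(\cC)\rangle$ has infinite rank. Daemi, Imori, Sato, Scaduto and Taniguchi~\cite{DISST} proved the same for each $\langle\Wh^n(\cC)\rangle$. See also \cite{HPC,NST,DHMS,So}. These results concern satellites of chosen companions. A relation in a graded quotient involves any number of knots $P^{n+1}(J)$ with \emph{arbitrary} companions $J$, so Question~\ref{question:main} calls for an estimate that is uniform over all knots.

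\subsubsection*{Whitehead doubling}

Our main result is the following.

\begin{theoremalpha}\label{theorem:whitehead}
The quotient $\langle\Wh^n(\cC)\rangle/\langle\Wh^{n+1}(\cC)\rangle$ has infinite rank for every $n\ge0$.
\end{theoremalpha}

One sequence of companions serves for all $n\ge2$. Let $T_m$ be the positive torus knot $T_{m,m^2+1}$, $m\ge2$. For each $n\ge2$, we show that the knots $\Wh^n(T_m)$ are linearly independent in the $n$th quotient after finitely many of them are discarded.

\subsubsection*{Other unknotted patterns}

A pattern $P$ is \emph{unknotted} if $P(U)=U$. If in addition its winding number is zero, then every $P(K)$ is topologically slice. Let $\ts\colon\cC\to\Z$ be the instanton homomorphism of~\cite{DISST}. It equals the slice genus on quasipositive knots.

\begin{theoremalpha}\label{theorem:general}
Let $P$ be an unknotted pattern with winding number zero, and let $n\ge2$. If $\ts(P^n(K))\ne0$ for some knot $K$, then $\langle P^n(\cC)\rangle/\langle P^{n+1}(\cC)\rangle$ has infinite rank. The same holds for $n=1$ if $P$ is a composition of two unknotted patterns with winding number zero.
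\end{theoremalpha}

The condition on $\ts$ holds for all $n$ if $P$ preserves the class of nontrivial strongly quasipositive knots. This is the case for $\Wh$~\cite{Rud}, and a large family of further examples is given in \cite[Section~1]{DISST}. Question~\ref{question:main} remains open for general patterns. In particular, our instanton argument does not cover $n=1$ for a general unknotted pattern. For $\Wh$ we deduce that case from known results in Heegaard Floer theory.

\subsubsection*{Depth and energy}

Nozaki, Sato and Taniguchi~\cite{NST} used the Chern--Simons filtration on instanton homology to define a homology cobordism invariant $r_0(Y)\in(0,\infty]$ of homology spheres. Closely related invariants are due to Daemi~\cite{Dae}. For a knot $K$ we put
\begin{equation}\label{equation:R}
R(K)=\inf_{k\ge1}r_0\bigl(S^3_{1/k}(K)\bigr),\qquad \uR(K)=\min\{R(K),R(-K)\}.
\end{equation}
These are concordance invariants with values in $[0,\infty]$. We prove Theorem~\ref{theorem:general} by showing that the infimum of $\uR$ on $\langle P^{n+1}(\cC)\rangle$ is strictly larger than its infimum on $\langle P^n(\cC)\rangle$. The next theorem says that these infima grow at least linearly.

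\begin{theoremalpha}\label{theorem:depth}
For each unknotted pattern $P$ with winding number zero, there is $\epsilon>0$ such that $\uR(K)\ge\epsilon\lfloor n/3\rfloor$ for all $n$ and all $K\in\langle P^n(\cC)\rangle$. Consequently, $\ts$ vanishes on $\bigcap_n\langle P^n(\cC)\rangle$.
\end{theoremalpha}

Thus $\ts$ maps every term of the Whitehead filtration onto $\Z$, but is zero on the intersection.

It was shown in~\cite{NST} that $r_0$, when finite, drops strictly across a simply connected negative definite cobordism. Our new ingredient is a local and uniform form of this phenomenon. Three consecutive pattern exteriors carry a perfect normal subgroup. A connection cannot pass from nontrivial to trivial holonomy on this subgroup without spending a definite amount of energy on these three pieces. The amount does not depend on the rest of the manifold, and hence does not depend on the companion.

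\subsubsection*{An application}

Every topologically slice knot bounds a smoothly embedded Casson handle in $D^4$, by work of Quinn~\cite{Qui}; see also~\cite{Ray}. We say that a Casson handle has \emph{bounded branching} if there is a common bound for the numbers of kinks of its kinky handles. This allows the total number of kinks in a stage to grow exponentially.

\begin{theoremalpha}\label{theorem:casson}
A knot $K$ with $\ts(K)\ne0$ bounds no Casson handle of bounded branching in $D^4$.
\end{theoremalpha}

For example, the Whitehead double of the right-handed trefoil bounds Casson handles, and all of them have unbounded branching. The closest earlier work known to us is that of Kato~\cite{Kat04,Kat08}. He used gauge theory on manifolds with tree-like ends to show that certain Casson handles in the K3 surface cannot all be of what he calls bounded type.

\subsubsection*{Organization of the paper}

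Section~\ref{section:low} treats the cases $n=0,1$ of Theorem~\ref{theorem:whitehead}. Section~\ref{section:preliminary} recalls filtered instanton homology and establishes the formal properties of $R$. Theorems~\ref{theorem:whitehead} and~\ref{theorem:general} are proved in Section~\ref{section:main}, Theorem~\ref{theorem:depth} in Section~\ref{section:depth}, and Theorem~\ref{theorem:casson} in Appendix~\ref{section:casson}.

Manifolds and knots are smooth and oriented, and connections are $SU(2)$-connections. We write $\ncl{S}$ for the normal closure of $S$. When only membership in a normal subgroup matters, we ignore base points and orientations of curves.

\section{The first two graded quotients}\label{section:low}

In this section we prove Theorem~\ref{theorem:whitehead} for $n=0,1$. The methods used here play no role in the later sections.

Whitehead doubles are algebraically slice. So $\cC/\langle\Wh(\cC)\rangle$ surjects onto the algebraic concordance group, which has infinite rank (see also \cite[Proposition~1.2]{CK}).

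For $n=1$ we use the following results. Here $\Sigma_2(K)$ is the double branched cover, $\F=\Z/2$, and $u$ is the variable of Heegaard Floer homology.

\begin{enumerate}
\item The local equivalence class of the involutive Floer complex of $\Sigma_2(K)$ is an additive concordance invariant of $K$~\cite{HMZ}. Dai, Hom, Stoffregen and Truong~\cite{DHST} define integer-valued homomorphisms $\phi_i$, $i\ge1$, on such classes. The value $\phi_i(Y)$ is a signed count of the summands $\F[u]/u^i$ in the homology of the standard complex of $Y$, and this homology embeds in $HF^-(Y)$. Hence $\phi_i(Y)=0$ if $u^{i-1}HF_{\mathrm{red}}(Y)=0$.
\item $\Sigma_2(\Wh(K))=S^3_{1/2}(K\#K^r)$, where $K^r$ is the reverse of $K$ \cite[Proposition~6.1]{MO}.
\item If $Y$ is a nonzero rational surgery on a knot of genus $g$ in $S^3$, then $u^{2g}HF_{\mathrm{red}}(Y)=0$. A sharper bound is proved in~\cite{Gai}.
\item $\phi_i\bigl(\Sigma_2(\Wh(T_{2,2j+1}))\bigr)=\pm\delta_{ij}$. This is the computation behind \cite[Theorem~1.10]{DHMS}. Indeed, by (2) and the surgery formula \cite[Theorem~2.13]{DHMS}, the local class is represented up to grading shift by the complex with generators $x,\iota x,y$ and $\partial x=\partial\iota x=u^jy$. This is the dual of the complex $X_j$ of~\cite{DHST}.
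\end{enumerate}

For any $J$, the knot $\Wh(J)\#\Wh(J)^r$ has genus at most 2. By (1)--(3), the homomorphisms $\phi_i\circ\Sigma_2$ with $i\ge5$ vanish on $\langle\Wh^2(\cC)\rangle$. By (4), the knots $\Wh(T_{2,2j+1})$, $j\ge5$, are linearly independent modulo this subgroup. This proves the case $n=1$.

\section{Preliminaries on filtered instanton homology}\label{section:preliminary}

\subsection{The invariant $r_0$}

We use the following formal properties. The first two are part of \cite[Theorem~1.1]{NST}. The third combines two statements about the Fr{\o}yshov invariant $h$: if $\ts(K)>0$ then $h(S^3_1(K))<0$ \cite[Section~1]{DISST}, and if $h(Y)<0$ then $r_0(Y)<\infty$ \cite[Corollary~1.3]{NST}.

\begin{theorem}[\cite{NST,DISST}]\label{theorem:r0}
Let $Y$ and $Y'$ be integral homology spheres. We have $r_0(S^3)=\infty$, and the following hold.
\begin{enumerate}
\item If $W$ is a negative definite cobordism with $\partial W=Y\sqcup-Y'$, then $r_0(Y')\le r_0(Y)$.
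\item $r_0(Y\#Y')\ge\min\{r_0(Y),r_0(Y')\}$.
\item If $\ts(K)>0$, then $r_0(S^3_1(K))<\infty$.
\end{enumerate}
\end{theorem}

We also need the instantons that lie behind (1), so we recall the construction from \cite[Sections~2 and~3]{NST}; see also~\cite{Don}. Fix all Riemannian metrics, and take a sequence of nondegenerate regular holonomy perturbations $\pi$ tending to zero. We write $o(1)$ for a quantity that tends to zero along the sequence.

Let $C_*(Y)$ be the $\Z$-graded Floer complex over $\Q$. It is generated by the irreducible critical points of the perturbed Chern--Simons functional $\cs_\pi$, modulo gauge transformations of degree zero. The trivial connection $\theta$ has value $0$, and $\cs_\pi$ decreases along trajectories. For a chain $x$, let $\ell(x)$ be the largest value of $\cs_\pi$ on a generator occurring in $x$, with $\ell(0)=-\infty$. Counting trajectories to $\theta$ defines a linear map $D\colon C_1(Y)\to\Q$.

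Let $\lambda_Y>0$ be the least distance between distinct critical values of the unperturbed functional. We call $x\in C_1(Y)$ \emph{detecting} if
\[
D(x)\ne0\quad\text{and}\quad\ell(\partial x)<-\lambda_Y/2.
\]
By definition, $r_0(Y)$ is the threshold value of $r$ above which $D$ is cohomologically nontrivial on the part of the complex with levels in $(-\lambda_Y/2,r)$. Equivalently,
\begin{equation}\label{equation:r0}
\min\{\ell(x)\mid x\text{ is detecting}\}\longrightarrow r_0(Y)\quad\text{as }\pi\to0,
\end{equation}
where the minimum of the empty set is $\infty$.

Now let $W$ be negative definite with $H_1(W)=0$ and $\partial W=Y\sqcup-Y'$. Put
\[
W^*=Y\times(-\infty,0]\;\cup\;W\;\cup\;Y'\times[0,\infty),
\]
with any metric that is a product on the ends. Counting perturbed instantons on $W^*$ gives a degree zero chain map $\Phi\colon C_*(Y)\to C_*(Y')$. Counting those with limit $\theta$ on $Y'$ gives a map $\psi\colon C_0(Y)\to\Q$. With suitable signs, these satisfy
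\begin{equation}\label{equation:cobordism}
D\Phi=\pm D+\psi\partial.
\end{equation}

In the next lemma, a \emph{slab} is a subset $Y\times[t-1,t]$. The lemma records what the proof of Theorem~\ref{theorem:r0}(1) in~\cite{NST} gives.

\begin{lemma}\label{lemma:instantons}
Suppose that $r_0(Y)<\infty$. Consider one of the following situations:
\begin{enumerate}
\item[(a)] $W^*=Y\times\R$ with any product metric, and $e=r_0(Y)$;
\item[(b)] $W^*$ is as above, and $e=r_0(Y)-r_0(Y')$.
\end{enumerate}
Then there are a flat connection $\alpha$ on $Y$ with nontrivial holonomy and connections $A_j$ on $W^*$, locally of class $L^2_3$, with the following properties.
\begin{enumerate}
\item As $t\to-\infty$, $A_j$ converges to the pullback of a connection $a_j$ on $Y$, and $a_j\to\alpha$ as $j\to\infty$. In case \textup{(a)}, $A_j$ converges to $\theta$ as $t\to\infty$. All convergence is uniform, up to gauge.
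\item Fix an integer $q$. If $Z_j$ is a union of at most $q$ slabs, together with $W$ in case \textup{(b)}, then
\[
\limsup_{j\to\infty}\|F_{A_j}\|^2_{L^2(Z_j)}\le8\pi^2e.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a perturbed instanton from $a$ to $b$. On a compact region between two slices, the Chern--Weil formula expresses $\|F_A\|_{L^2}^2$ as $8\pi^2$ times the drop of $\cs$, plus $2\|F_A^+\|_{L^2}^2$. The last term is $o(1)$ on $W$ and on each slab, uniformly, because $F_A^+$ is given by the perturbation. Also $\cs-\cs_\pi=o(1)$ uniformly, and $\cs_\pi$ is monotone on the cylindrical parts. So for any set $Z$ as in (2),
\begin{equation}\label{equation:energy}
\|F_A\|^2_{L^2(Z)}\le8\pi^2\bigl(\cs_\pi(a)-\cs_\pi(b)\bigr)+o(1).
\end{equation}
In particular $\cs_\pi(b)\le\cs_\pi(a)+o(1)$.

By \eqref{equation:r0}, there is a detecting chain $x$ with $\ell(x)=r_0(Y)+o(1)$. In case (a), some generator $a$ of $x$ has $D(a)\ne0$. Take a trajectory from $a$ to $\theta$.

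In case (b), we claim that $\Phi x$ is detecting when $\pi$ is small. The generators of $\partial\Phi x=\Phi\partial x$ have level at most $-\lambda_Y/2+o(1)$. Their levels lie within $o(1)$ of critical values of the unperturbed functional on $Y'$. These critical values must be negative, hence at most $-\lambda_{Y'}$. Thus $\ell(\partial\Phi x)<-\lambda_{Y'}/2$. By \eqref{equation:energy} with $b=\theta$ we have $\psi\partial x=0$, and so $D\Phi x\ne0$ by \eqref{equation:cobordism}. This proves the claim. It follows from \eqref{equation:r0} that $\Phi x$ contains a generator $b$ of level at least $r_0(Y')-o(1)$. Take an instanton from a generator $a$ of $x$ to $b$.

In both cases, \eqref{equation:energy} gives (2) for the resulting sequence $A_j$. The limits $a_j$ are irreducible, and their curvatures tend to zero in $L^4$. By Uhlenbeck compactness~\cite{Uhl}, a subsequence converges up to gauge, weakly in $L^4_1$ and hence uniformly, to a flat connection $\alpha$. Since $Y$ is a homology sphere, $\theta$ is nondegenerate. It is therefore the only critical point in a fixed neighborhood of itself for all small perturbations. Hence $\alpha$ is nontrivial.
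\end{proof}

\subsection{The knot invariant $R$}

Write $K\preceq K'$ if there is a simply connected negative definite 4-manifold $V$ containing an annulus $\Sigma$ such that
\[
\partial(V,\Sigma)=(S^3,K)\sqcup-(S^3,K')\quad\text{and}\quad[\Sigma]=0\in H_2(V,\partial V).
\]
Relations of this type go back to Cochran and Gompf~\cite{CG}. The relation is transitive. It implies $-K'\preceq-K$, and $P(K)\preceq P(K')$ for every pattern $P$. It holds when $K'$ is obtained from $K$ by $+1$-surgery on an unlink whose components have linking number zero with $K$. In particular, it holds when $K'$ is obtained by changing a negative crossing of $K$ to a positive one.

\begin{lemma}\label{lemma:R}
The function $R$ of \eqref{equation:R} is a concordance invariant with $R(U)=\infty$, and the following hold.
\begin{enumerate}
\item If $K\preceq K'$, then $R(K')\le R(K)$.
\item $R(K\#K')\ge\min\{R(K),R(K')\}$. Hence $\{K\mid\uR(K)\ge c\}$ is a subgroup of $\cC$ for each $c$.
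\item If $\ts(K)\ne0$, then $\uR(K)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exterior of the annulus $\Sigma$ has $H_1\cong\Z$, generated by a meridian, and has the same intersection form as $V$. So $1/k$-surgery along $\Sigma$ gives a negative definite cobordism with boundary $S^3_{1/k}(K)\sqcup-S^3_{1/k}(K')$. Theorem~\ref{theorem:r0}(1) gives (1) and concordance invariance. Statement (3) follows from Theorem~\ref{theorem:r0}(3).

For (2) we use a cobordism of the kind constructed by Owens and Strle~\cite{OS}. Here is a direct description. Place $K$ and $K'$ on opposite sides of a sphere, and join the boundaries of their tubular neighborhoods by a tube that meets the sphere in one circle $z$. Let $F$ be the resulting genus two surface, and let $a,b\subset F$ be the zero-framed longitudes. Cutting $F$ along $a$ and $b$ gives a four-holed sphere. So there is a lantern relation
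\[
t_a^2t_b^2=t_xt_yt_z
\]
among left-handed Dehn twists, where $x$ and $y$ each meet $z$ twice and represent $a+b$ and $a-b$ in some order. The one representing $a+b$ is the knot $K\#K'$. The Seifert form of $F$ vanishes on the span of $a$ and $b$. Hence all surface framings of these curves are zero, and so are all linking numbers of copies on different levels of $F\times[0,1]$.

A $+1$-surgery on such a curve amounts to cutting along its level and regluing by a left-handed twist. The $k$th power of the relation therefore shows that
\[
Y'=S^3_{1/2k}(K)\#S^3_{1/2k}(K')
\]
is obtained by $+1$-surgery on $k$ copies of each of $x$, $y$ and $z$. The surgeries on the $k$ copies of $K\#K'$ alone give $Y=S^3_{1/k}(K\#K')$. The other $2k$ curves have the identity as their linking matrix in $Y$. Reversing the orientation of the trace of their surgery gives a negative definite cobordism with boundary $Y\sqcup-Y'$. By Theorem~\ref{theorem:r0}, $r_0(Y)\ge r_0(Y')\ge\min\{R(K),R(K')\}$ for every $k$.
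\end{proof}

\section{Graded quotients of infinite rank}\label{section:main}

In this section we prove the following statement about compositions of possibly distinct patterns. Recall that $T_m=T_{m,m^2+1}$.

\begin{theorem}[Generalization of Theorem~\ref{theorem:general}]\label{theorem:composition}
Let $\Pi=P_1\circ\cdots\circ P_n$, where $n\ge2$ and the $P_i$ are unknotted patterns with winding number zero. Let $Q$ be any pattern with winding number zero. Suppose that $\uR(\Pi(K))<\infty$ for some $K$. Then, for one choice of sign and some $m_0$, the knots $\Pi(\pm T_m)$, $m\ge m_0$, are linearly independent in
\[
\langle\Pi(\cC)\rangle/\langle(\Pi\circ Q)(\cC)\rangle.
\]
The positive sign works if $\inf_KR(\Pi(K))\le\inf_KR(-\Pi(K))$.
\end{theorem}

\subsection{Proof of Theorems~\ref{theorem:whitehead} and~\ref{theorem:general}}

Let $E_Q$ be the exterior of a winding number zero pattern $Q$ in the solid torus. We call a link $\gamma\subset E_Q$ \emph{adapted to $Q$} if
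\begin{enumerate}
\item its components bound disjoint disks in the solid torus and have linking number zero with $Q(U)$, and
\item the zero-framed longitude of $Q$ lies in $\ncl{\gamma}\subset\pi_1(E_Q)$.
\end{enumerate}
Let $Q^\gamma(J)$ be the knot in $S^3$ obtained from $Q(J)$ by $+1$-surgery on $\gamma$.

Adapted links always exist. Indeed, the longitude of $Q$ is null-homotopic in the solid torus, so crossing changes turn it into a trivial knot there. Each crossing change is guided by an arc, which we may take disjoint from $Q$ by general position. The result is a knot $\gamma$ that is trivial in the solid torus and homotopic in $E_Q$ to the longitude.

The key estimate is the following. Its proof occupies Sections~\ref{subsection:blocks} and~\ref{subsection:curvature}.

\begin{proposition}\label{proposition:uniform}
Let $\Pi$ be a composition of at least two unknotted patterns with winding number zero. Let $Q$ have winding number zero, and let $\gamma$ be adapted to $Q$. Then there is $\epsilon>0$ such that
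\[
R\bigl(\Pi(Q^\gamma(J))\bigr)+\epsilon\le R\bigl(\Pi(Q(J))\bigr)\quad\text{for every knot }J.
\]
\end{proposition}

\begin{lemma}\label{lemma:torus}
Let $\Pi$ be as in Proposition~\ref{proposition:uniform}.
\begin{enumerate}
\item For every knot $K$, we have $K\preceq T_m$ for all large $m$.
\item If $R(\Pi(T_m))<\infty$, then $R(\Pi(T_{m+1}))<R(\Pi(T_m))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the braid group on $m$ strands, let $\delta_m=\sigma_1\cdots\sigma_{m-1}$, and let $A_{ij}$ be the standard pure braid generators. The full twist is
\[
\Delta_m^2=A_{12}\,(A_{13}A_{23})\cdots(A_{1m}\cdots A_{m-1,m}),
\]
and $T_m$ is the closure of $\Delta_m^{2m}\delta_m$. Each $A_{ij}$ is conjugate to the square of a positive generator. So inserting a letter $A_{ij}$ in a braid word changes a negative crossing of the closure to a positive one.

(1) For some $p$, the knot $K$ is the closure of $\beta\delta_p$ with $\beta$ a pure braid. By stabilization it is the closure of $\beta\delta_m$ for all $m\ge p$. Write $\beta$ as a word in the $A_{ij}^{\pm1}$, and take $m$ at least the length of this word. By insertions we can cancel the negative letters, complete each positive letter to $\Delta_m^2$, and add further full twists until we reach $\Delta_m^{2m}$.

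(2) Let $L$ and $L'$ be the closures of
\[
\Delta_{m+1}^{2m}\delta_{m+1}\quad\text{and}\quad\sigma_1^2\cdots\sigma_m^2\,\Delta_{m+1}^{2m}\delta_{m+1}.
\]
Both $\Delta_m^2$ and $\sigma_1^2\cdots\sigma_m^2=A_{12}A_{23}\cdots A_{m,m+1}$ are obtained from the word $\Delta_{m+1}^2$ by deleting letters. Hence $T_m\preceq L$ and $L'\preceq T_{m+1}$.

Insert $(\sigma_1\sigma_1^{-1})\cdots(\sigma_m\sigma_m^{-1})$ at the beginning of the braid for $L$, and let $\gamma$ consist of the crossing circles of the $m$ negative crossings. Then $+1$-surgery on $\gamma$ turns $L$ into $L'$. The group of $L$ is generated by the meridians of the $m+1$ strands, and killing the $i$th circle identifies the $i$th meridian with the next one. So killing $\gamma$ makes the group cyclic, and kills the longitude. Place $L\cup\gamma$ in a ball in the solid torus, and regard $L$ as a pattern. Then $\gamma$ is adapted to it, and Proposition~\ref{proposition:uniform} gives $\epsilon>0$ such that
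\[
R(\Pi(T_{m+1}))+\epsilon\le R(\Pi(L'))+\epsilon\le R(\Pi(L))\le R(\Pi(T_m)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:composition}]
Let $c_\pm=\inf_KR(\pm\Pi(K))$. Each pattern $P$ has a mirror pattern $\bar P$ with $\bar P(-K)=-P(K)$. Mirroring all the patterns preserves the hypotheses and exchanges $c_+$ with $c_-$. So we may assume that $c_+\le c_-$. Then $c_+<\infty$.

Choose a link adapted to $Q$ and a link adapted to $\bar Q$. Apply Proposition~\ref{proposition:uniform} to $(\Pi,Q)$ and to the mirrored pair. We obtain $\epsilon>0$ such that, for every $J$,
\[
R\bigl(\Pi(Q(J))\bigr)\ge c_++\epsilon\quad\text{and}\quad R\bigl(-\Pi(Q(J))\bigr)\ge c_-+\epsilon.
\]
By Lemma~\ref{lemma:R}(2), it follows that
\begin{equation}\label{equation:subgroup-bound}
R(H)\ge c_++\epsilon\quad\text{for every }H\in\langle(\Pi\circ Q)(\cC)\rangle.
\end{equation}

Let $L_m=\Pi(T_m)$. By Lemmas~\ref{lemma:torus}(1) and~\ref{lemma:R}(1), $R(L_m)\to c_+$. For large $m$ we have $U=\Pi(U)\preceq L_m$, and hence $-L_m\preceq U$. Together with Lemma~\ref{lemma:torus}(2), this gives $m_0$ such that
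\begin{equation}\label{equation:decreasing}
c_++\epsilon>R(L_{m_0})>R(L_{m_0+1})>\cdots\quad\text{and}\quad R(-L_m)=\infty\text{ for }m\ge m_0.
\end{equation}

Suppose that a nontrivial linear combination $H=\sum_{m=m_0}^Mk_mL_m$ lies in $\langle(\Pi\circ Q)(\cC)\rangle$. We may assume that $k_M>0$. In $\cC$ we have
\[
L_M=H+(k_M-1)(-L_M)-\sum_{m=m_0}^{M-1}k_mL_m.
\]
By \eqref{equation:subgroup-bound} and \eqref{equation:decreasing}, the right-hand side is a sum of knots on each of which $R$ exceeds $R(L_M)$. This contradicts Lemma~\ref{lemma:R}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:general}]
Apply Theorem~\ref{theorem:composition} with $\Pi=P^n$ and $Q=P$, using Lemma~\ref{lemma:R}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:whitehead}]
By Section~\ref{section:low} we may assume that $n\ge2$. The knot $\Wh^n(T_{2,3})$ is strongly quasipositive of slice genus one~\cite{Rud}, so its $\ts$-invariant is $1$~\cite{DISST}. Thus Theorem~\ref{theorem:general} applies. Moreover, changing a crossing of the clasp shows that $U\preceq\Wh^n(K)$, so that $R(-\Wh^n(K))=\infty$ for all $K$. Hence the positive sign works in Theorem~\ref{theorem:composition}, as claimed in the introduction.
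\end{proof}

\subsection{Proof of Proposition~\ref{proposition:uniform}}\label{subsection:blocks}

\begin{definition}
A \emph{block} is a pair $(E,N)$, where $E$ is a compact connected 3-manifold and $N\subset\pi_1(E)$ is the normal closure of a finite set and satisfies $N=[N,N]$.
\end{definition}

We will deduce Proposition~\ref{proposition:uniform} from the following statement, which is proved in Section~\ref{subsection:curvature}. The point is that $\epsilon$ is chosen before $Y$.

\begin{proposition}\label{proposition:gap}
Let $(E,N)$ be a block, and let $\gamma$ be a framed link in the interior of $E$ with $N\subset\ncl{\gamma}$. Then there is $\epsilon>0$ with the following property. Suppose that $E$ is embedded in a homology sphere $Y$, that the image of $N$ normally generates $\pi_1(Y)$, and that the linking matrix of $\gamma$ in $Y$ is the identity. If $Y'$ is the result of surgery on $\gamma$, then
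\[
r_0(Y')+\epsilon\le r_0(Y).
\]
\end{proposition}

We first find blocks in the exterior of an iterated satellite. Let $K=(P_1\circ\cdots\circ P_l)(J)$, where all the patterns have winding number zero. The exterior of $K$ is the union of the pattern exteriors $E_1,\ldots,E_l$ and the exterior of $J$. Here $E_i$ is the exterior of the link $P_i(U)\cup\eta_i$ in $S^3$, where $\eta_i$ is the axis. Let $a_i,a_i'$ be the meridian and longitude of $P_i(U)$, and let $b_i,b_i'$ be those of $\eta_i$. The gluing identifies
\begin{equation}\label{equation:gluing}
a_{i+1}=b_i'\quad\text{and}\quad a_{i+1}'=b_i.
\end{equation}
The following hold in $\pi_1(E_i)$.
\begin{itemize}
\item[(G1)] The meridians normally generate the group, and the longitudes lie in its commutator subgroup.
\item[(G2)] $a_i'\in\ncl{a_i}$.
\item[(G3)] If $P_i$ is unknotted, then $a_i',b_i'\in\ncl{b_i}$.
\end{itemize}
Property (G1) holds because the linking number is zero. The other two follow from it, since killing one meridian leaves the group of the other component, which is abelian when that component is unknotted.

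\begin{lemma}\label{lemma:perfect}
Suppose that $2\le i<l$ and that $P_1,\ldots,P_i$ are unknotted. Let $E=E_{i-1}\cup E_i\cup E_{i+1}$ and $N=\ncl{a_{i+1}'}\subset\pi_1(E)$. Then $(E,N)$ is a block, and the image of $N$ normally generates $\pi_1(S^3_{1/k}(K))$ for every integer $k\ne0$.
\end{lemma}

\begin{proof}
By \eqref{equation:gluing}, $b_i\in N$. By (G3) for $E_i$, we have $b_{i-1}=a_i'\in N$. By (G3) for $E_{i-1}$, we have $a_i=b_{i-1}'\in N$. By (G1), $N$ therefore contains the image of $\pi_1(E_i)$, and $a_{i+1}=b_i'\in[N,N]$. Since $[N,N]$ is normal in $\pi_1(E)$, (G2) gives $a_{i+1}'\in[N,N]$. Thus $N$ is perfect.

By (G3) and \eqref{equation:gluing}, $a_j'\in\ncl{a_{j+1}'}$ for all $j\le i$. So killing $N$ in the group of $S^3_{1/k}(K)$ kills the longitude $a_1'$ of $K$. The surgery relation then kills the meridian, and hence the whole group.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:uniform}]
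Write $\Pi=P_1\circ\cdots\circ P_n$ and $P_{n+1}=Q$. Let $(E,N)$ be the block of Lemma~\ref{lemma:perfect} for $i=n$. Since $\gamma$ is adapted to $Q$, we have $N\subset\ncl{\gamma}$. Give $\gamma$ the $+1$ framing, and let $\epsilon$ be the constant of Proposition~\ref{proposition:gap}. None of these choices involves $J$ or a surgery coefficient $1/k$.

Now let $Y=S^3_{1/k}\bigl(\Pi(Q(J))\bigr)$. The components of $\gamma$ are null-homologous in $E_Q$. So their linking matrix in $Y$ is the same as in $S^3$, namely the identity. Surgery on $\gamma$ turns the exterior of $Q(J)$ into that of $Q^\gamma(J)$, and preserves the meridian and longitude. By Lemma~\ref{lemma:perfect} and Proposition~\ref{proposition:gap},
\[
r_0\Bigl(S^3_{1/k}\bigl(\Pi(Q^\gamma(J))\bigr)\Bigr)+\epsilon\le r_0(Y).
\]
Take the infimum over $k\ge1$.
\end{proof}

\subsection{Perfect subgroups and curvature}\label{subsection:curvature}

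For $g\in SU(2)$, let $|g|=\|g-1\|$ in the operator norm. This function is bounded by 2, subadditive, and invariant under conjugation and inversion. Since $gh-hg=(g-1)(h-1)-(h-1)(g-1)$, it satisfies
\begin{equation}\label{equation:commutator}
\bigl|[g,h]\bigr|\le2\,|g|\,|h|.
\end{equation}
This is the classical estimate behind the theorems of Jordan and Zassenhaus. It shows that a representation which is close to trivial on the normal generators of a perfect subgroup is trivial on that subgroup. The next lemma extends this from flat connections to arbitrary ones. No differential equation is assumed. Connections are locally of class $L^2_3$, and hence continuous.

\begin{lemma}\label{lemma:curvature}
Let $X$ be a Riemannian 4-manifold without boundary, and let $\Omega\subset X$ be a connected open set. Let $S$ be a nonempty finite set of smooth based loops in $\Omega$ such that $N=\ncl{S}\subset\pi_1(\Omega)$ is perfect. Then there are a constant $C>0$ and a gauge invariant function $\mu\ge0$ on the connections over $\Omega$ with the following properties.
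\begin{enumerate}
\item The function $\mu$ is continuous under uniform convergence on compact sets. If $A$ is flat, then $\mu(A)=\max_{s\in S}|\hol_A(s)|$.
\item $\mu(A)\le C\mu(A)^2+C\|F_A\|_{L^2(\Omega)}$ for every connection $A$ over $\Omega$.
\item If $N$ has trivial image in $\pi_1(X)$, then $\mu(A|_\Omega)\le C\|F_A\|_{L^2(X)}$ for every connection $A$ over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N$ is perfect, each $s\in S$ is homotopic in $\Omega$ to a loop of the form
\begin{equation}\label{equation:word}
\textstyle\prod_i[v_{s,i},w_{s,i}],
\end{equation}
where each $v_{s,i}$ and $w_{s,i}$ is a concatenation of conjugates of loops in $S^{\pm1}$. Fix these loops and homotopies, all piecewise smooth, and let $Z_0\subset\Omega$ be a compact set containing them. In the situation of (3), also fix a null-homotopy in $X$ of each $s$. Let $Z\subset X$ be a compact set containing $Z_0$ and these null-homotopies.

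The $L^2$-norm of the curvature does not control its integral over a single surface, so we average over a family. Choose compactly supported vector fields $\xi_1,\ldots,\xi_d$ on $X$ that span the tangent space at each point of $Z$. For $x\in\R^d$, let $\varphi_x$ be the time one flow of $\sum x_i\xi_i$. Choose a closed ball $B$ about $0$ so small that $\varphi_x(Z_0)\subset\Omega$ for $x\in B$, and that $x\mapsto\varphi_x(p)$ is a submersion near $B$ for each $p\in Z$. Let $dx$ be Lebesgue measure on $B$, normalized to have mass one. For a loop $c$ in $Z_0$, put
\[
|c|_x=|\hol_A(\varphi_x\circ c)|,\qquad\langle c\rangle=\int_B|c|_x\,dx,\qquad\mu(A)=\max_{s\in S}\,\langle s\rangle.
\]
Property (1) is immediate. In proving (2) and (3) we may assume that $A$ is smooth, by approximation on a compact set. Below, $\lesssim$ denotes an inequality up to a constant independent of $A$.

By the submersion property and compactness, the pushforward of $dx$ under $x\mapsto\varphi_x(p)$ has bounded density, uniformly in $p\in Z$. Therefore
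\begin{equation}\label{equation:average}
\int_B|F_A|(\varphi_x(p))\,dx\lesssim\|F_A\|_{L^2(\Omega)}\quad\text{for }p\in Z_0.
\end{equation}
If $A$ is defined over $X$, the same holds for $p\in Z$ with $X$ in place of $\Omega$. We combine this with the standard estimate for the variation of holonomy: if $H\colon S^1\times[0,1]\to X$ is a homotopy from $c_0$ to $c_1$, then
\begin{equation}\label{equation:stokes}
\bigl|\,|\hol_A(c_0)|-|\hol_A(c_1)|\,\bigr|\lesssim\int_{S^1\times[0,1]}|H^*F_A|.
\end{equation}

First let $H$ be one of the fixed homotopies. Apply \eqref{equation:stokes} to $\varphi_x\circ H$, integrate over $x$, and use \eqref{equation:average}. The null-homotopies give (3). The homotopies to \eqref{equation:word}, together with subadditivity, give
\begin{equation}\label{equation:first}
\langle s\rangle\lesssim\sum_i\bigl\langle[v_{s,i},w_{s,i}]\bigr\rangle+\|F_A\|_{L^2(\Omega)}.
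\end{equation}

Next let $v=v_{s,i}$ and $w=w_{s,i}$. Apply \eqref{equation:stokes} to the homotopy $t\mapsto\varphi_{(1-t)x+ty}\circ v$, and integrate over $(x,y)\in B\times B$. For each $t$, one of $t$ and $1-t$ is at least $1/2$. So the distribution of $(1-t)x+ty$ has density at most $2^d$ with respect to $dx$. By \eqref{equation:average}, we obtain
\[
\int_B\bigl|\,|v|_x-\langle v\rangle\bigr|\,dx\le\int_B\int_B\bigl|\,|v|_x-|v|_y\bigr|\,dx\,dy\lesssim\|F_A\|_{L^2(\Omega)}.
\]
Subadditivity and conjugation invariance give $\langle v\rangle,\langle w\rangle\lesssim\mu(A)$. Using \eqref{equation:commutator} and $|w|_x\le2$, we conclude that
\[
\bigl\langle[v,w]\bigr\rangle\le2\int_B|v|_x|w|_x\,dx
\le2\langle v\rangle\langle w\rangle+4\int_B\bigl|\,|v|_x-\langle v\rangle\bigr|\,dx
\lesssim\mu(A)^2+\|F_A\|_{L^2(\Omega)}.
\]
Together with \eqref{equation:first}, this proves (2).
\end{proof}

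We will use the following two consequences of (1) and (2).
\begin{itemize}
\item[(E1)] If $A$ is flat and its holonomy is nontrivial on $N$, then $\mu(A)\ge1/C$.
\item[(E2)] If $\mu(A)=1/(2C)$, then $\|F_A\|_{L^2(\Omega)}\ge1/(4C^2)$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{proposition:gap}]
Let $X_0$ be $E\times[0,1]$ with 2-handles attached along $\gamma\times1$. Fix a metric on $E$. Fix a metric on $X_0$ that is the product metric near $E\times0$ and $\partial E\times[0,1]$, and is a product near the upper boundary. Let $X$ be the interior of $(E\times[-1,0])\cup X_0$, and let $\Omega=\operatorname{int}E\times(-1,0)$. Since $N\subset\ncl{\gamma}$, the image of $N$ in $\pi_1(X)$ is trivial. Let $C$ and $\mu$ be given by Lemma~\ref{lemma:curvature}, and define $\epsilon$ by
\begin{equation}\label{equation:epsilon}
8\pi^2\epsilon=\frac1{16C^4}.
\end{equation}

Now let $Y$ be as in the statement. We may assume that $r_0(Y)<\infty$. Let $W$ be the trace of the surgery on $\gamma\subset Y$, with its orientation reversed. It is negative definite, $H_1(W)=0$, and $\partial W=Y\sqcup-Y'$. Extend the metric of $E$ over $Y$, and give $W^*$ the product metric outside $X_0$. Then $X$ is isometrically embedded in $W^*$. Let $A_j$, $a_j$ and $\alpha$ be given by Lemma~\ref{lemma:instantons}(b).

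For $t\le0$, let $\mu_j(t)$ be the value of $\mu$ on the restriction of $A_j$ to $\operatorname{int}E\times(t-1,t)$, identified with $\Omega$ by translation. This is a continuous function of $t$. The holonomy of $\alpha$ is nontrivial on $N$, because $N$ normally generates $\pi_1(Y)$. By (E1) and Lemma~\ref{lemma:instantons}(1),
\[
\lim_{t\to-\infty}\mu_j(t)>\frac1{2C}\quad\text{for all large }j.
\]
If $\mu_j(0)\ge1/(2C)$, then $\|F_{A_j}\|_{L^2(X)}\ge1/(2C^2)$ by Lemma~\ref{lemma:curvature}(3). Otherwise $\mu_j(t)=1/(2C)$ for some $t$, and (E2) applies to the slab $Y\times[t-1,t]$. In either case there is a union $Z_j$ of $W$ and one slab such that
\[
\|F_{A_j}\|^2_{L^2(Z_j)}\ge\frac1{16C^4}=8\pi^2\epsilon.
\]
Lemma~\ref{lemma:instantons}(2) now gives $\epsilon\le r_0(Y)-r_0(Y')$.
\end{proof}

This completes the proofs of Theorems~\ref{theorem:whitehead}, \ref{theorem:general} and~\ref{theorem:composition}.

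\section{The intersection of the filtration}\label{section:depth}

In this section we prove Theorem~\ref{theorem:depth}. The reason for the linear growth is that the energies spent on disjoint blocks add.

\begin{proposition}\label{proposition:additive}
To each block $(E,N)$ one can assign a number $\epsilon(E,N)>0$ with the following property. Let $Y$ be a homology sphere with $r_0(Y)<\infty$, and suppose that finitely many blocks $(E_i,N_i)$ are embedded in $Y$ with disjoint interiors. Then there is a nontrivial representation $\alpha\colon\pi_1(Y)\to SU(2)$ such that
\[
r_0(Y)\ge\sum_{i\,:\,\alpha(N_i)\ne1}\epsilon(E_i,N_i).
\]
The embeddings need not preserve orientation.
\end{proposition}

\begin{proof}
Given $(E,N)$, fix a metric on $E$. Apply Lemma~\ref{lemma:curvature} with $X=\Omega=\operatorname{int}E\times(-1,0)$, and define $\epsilon(E,N)$ by \eqref{equation:epsilon}. Orientations play no role in this.

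By removing collars, we may assume that the $E_i$ are disjoint in $Y$. Extend their metrics over $Y$, and let $A_j$ and $\alpha$ be given by Lemma~\ref{lemma:instantons}(a). Suppose that $\alpha(N_i)\ne1$. Let $C$ be the constant of the $i$th block, and define $\mu_j(t)$ for this block as in the preceding proof, now for all $t\in\R$. For large $j$, the limit of $\mu_j(t)$ exceeds $1/(2C)$ as $t\to-\infty$, and is $0$ as $t\to\infty$. By (E2), there is $t_{ij}$ such that
\[
\|F_{A_j}\|^2_{L^2(E_i\times[t_{ij}-1,\,t_{ij}])}\ge8\pi^2\epsilon(E_i,N_i).
\]
For fixed $j$ these regions are disjoint, and they lie in a union of slabs whose number is independent of $j$. The conclusion follows from Lemma~\ref{lemma:instantons}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:depth}]
Apply Lemma~\ref{lemma:perfect} to $P^n(J)$ with $i=2,5,8,\ldots$ and $i<n$. This gives $\lfloor n/3\rfloor$ copies, with disjoint interiors, of one block $(E,N)$ that depends only on $P$. They lie in both
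\[
S^3_{1/k}(P^n(J))\quad\text{and}\quad S^3_{1/k}(-P^n(J))=-S^3_{-1/k}(P^n(J)),
\]
and each copy of $N$ normally generates the fundamental group of either manifold. By Proposition~\ref{proposition:additive}, $\uR(P^n(J))\ge\epsilon(E,N)\lfloor n/3\rfloor$ for every $J$. By Lemma~\ref{lemma:R}(2), the same bound holds on $\langle P^n(\cC)\rangle$. Hence $\uR=\infty$ on the intersection of these subgroups, and $\ts$ vanishes there by Lemma~\ref{lemma:R}(3).
\end{proof}

\appendix

\section{Casson handles of bounded branching}\label{section:casson}

We refer to \cite{Fre,GS,Ray} for kinky handles, Casson towers and their Kirby diagrams. A knot $K$ \emph{bounds} a tower if the tower is smoothly embedded in $D^4$ and meets $S^3$ in its attaching region, which is a tubular neighborhood of $K$. A Casson handle contains towers of every height, formed by its initial stages. So Theorem~\ref{theorem:casson} follows from Lemma~\ref{lemma:R}(3) and the next result.

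\begin{theorem}
For each integer $d$ there is $\epsilon>0$ with the following property. If $K$ bounds a Casson tower of height $3q+1$ in which every kinky handle has at most $d$ kinks, then $\uR(K)\ge q\epsilon$.
\end{theorem}

\begin{proof}
Since $-K$ bounds the mirror tower, it suffices to estimate $R(K)$. Let $T$ be the union of the first $3q$ stages. Blow up the double points of the cores of the last stage, using copies of $\overline{\mathbb{CP}}{}^2$. These cores become disjoint embedded disks, and their neighborhoods are 2-handles attached to $T$. Whatever their framings, they cancel the 1-handles of $T$. So their union with $T$ is a 4-ball $B$.

Let $K'\subset\partial B$ be the attaching circle of $T$. Add an exterior collar $S^3\times[0,1]$ to the blown-up 4-ball, and remove the interior of $B$. The result is simply connected and negative definite, and it contains the annulus $K\times[0,1]$ from $K'$ to $K$. This annulus is null-homologous, because its union with the core of the first stage misses the exceptional spheres. Thus $K\preceq K'$, and $R(K)\ge R(K')$.

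We now describe the exterior of $K'$. The standard diagram of a kinky handle $v$ is a link in $S^3$. It consists of the attaching circle and one dotted circle for each kinky handle $w$ attached to $v$ in the next stage. We call such a $w$ a child of $v$. All linking numbers in the diagram vanish. The attaching circle is unknotted, and it is null-homotopic in the complement of the dotted circles.

Let $E_v$ be the exterior of this link. Let $a_v,a_v'$ be the meridian and longitude of the attaching circle, and let $b_{v,w},b_{v,w}'$ be those of the dotted circles. The exterior of $K'$ is the union of the $E_v$ for $v$ in $T$, together with solid tori coming from the 2-handles. As in \eqref{equation:gluing}, the pieces are glued by $a_w=b_{v,w}'$ and $a_w'=b_{v,w}$. Properties (G1) and (G2) hold for $E_v$. Property (G3) holds in the following form: all the longitudes lie in the normal closure of the set of all $b_{v,w}$.

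Let $z$ be a kinky handle in stage $3i+1$, where $0\le i<q$. Let $E^z$ be the union of $E_z$ and the pieces of the children and grandchildren of $z$. Let $N^z\subset\pi_1(E^z)$ be the normal closure of the longitudes $a_w'$ of the grandchildren. We check that $N^z$ is perfect, as in Lemma~\ref{lemma:perfect}. For each child $v$ of $z$, the group $N^z$ contains all $b_{v,w}$, and hence contains $a_v'=b_{z,v}$ by (G3). By (G3) for $z$, it contains each $b_{z,v}'=a_v$. So it contains the image of each $\pi_1(E_v)$. By (G1), $a_w=b_{v,w}'\in[N^z,N^z]$ for each grandchild $w$. By (G2), $a_w'\in[N^z,N^z]$, as required.

The blocks $(E^z,N^z)$ have disjoint interiors. Since no kinky handle has more than $d$ kinks, they belong to a finite list of diffeomorphism types depending only on $d$. Let $\epsilon$ be the least of the numbers that Proposition~\ref{proposition:additive} assigns to these types.

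Let $\alpha$ be a nontrivial representation of $\pi_1(S^3_{1/k}(K'))$, and fix $i$. Suppose that $\alpha$ kills $N^z$ for all $z$ in stage $3i+1$. Then it kills $a_w'$ for all $w$ in stage $3i+3$. Applying (G3) one stage at a time, we see that it kills the longitude of $K'$. By the surgery relation $\alpha$ is trivial, a contradiction. So $\alpha$ is nontrivial on the subgroups of at least $q$ of the blocks. Proposition~\ref{proposition:additive} gives $r_0(S^3_{1/k}(K'))\ge q\epsilon$ for every $k$. Therefore $R(K)\ge R(K')\ge q\epsilon$.
\end{proof}

\end{document}
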